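# Boundedness of fourfolds in $\mathbb P^7$ not of general type, and the canonical bundle of $n$-folds in $\mathbb P^{2n}$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Smooth $n$-folds in $\mathbb P^N$ that are not of general type are conjectured to have bounded degree when $N\le 2n$. In the boundary cases $N=2n-1$ and $N=2n$, this was known only in codimension at most two. We prove it for fourfolds in $\mathbb P^7$. For every $n$ and every $N\le 2n$, we prove that smooth $n$-folds not of general type lie on a hypersurface of bounded degree. We also prove that those whose surface section is not of general type form finitely many families.

## 1. Introduction

We work over $\mathbb C$, and varieties are irreducible. The following conjecture, stated for example in [IT], extends the Hartshorne–Lichtenbaum conjecture on rational surfaces in $\mathbb P^4$.

**Conjecture.** If $N\le 2n$, the smooth $n$-folds in $\mathbb P^N$ that are not of general type have bounded degree. Equivalently, they form finitely many families.

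The range is optimal, since every smooth projective $n$-fold embeds in $\mathbb P^{2n+1}$ with arbitrarily large degree.

### Previous results

The conjecture was proved for surfaces in $\mathbb P^4$ by Ellingsrud and Peskine [EP], and for threefolds in $\mathbb P^5$ by Braun, Ottaviani, Schneider and Schreyer [BOSS]. Schneider [Sc] proved it for $N\le 2n-2$, where the Barth–Larsen theorem makes $K_X$ a multiple of the hyperplane class.

The analogue for codimension two subvarieties of quadrics is due to Arrondo–Sols [AS], de Cataldo [dC1] and Fania–Ottaviani [FO]. Its adjunction-theoretic side is studied in [dC2]. For other ambient varieties see [CD, BCD].

For $N=2n-1$ or $2n$ and codimension at least three, only special classes had been treated:

* Ionescu and Toma [IT] bounded Fano $n$-folds in $\mathbb P^{2n}$, Fano fibrations over curves in $\mathbb P^{2n-1}$, and certain scrolls.
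* Fania and Ottaviani [FO] took up fourfolds in $\mathbb P^7$. They bounded quadric bundles over surfaces, except those lying on a fivefold of degree $8$.
* Sabatino [Sa] bounded threefolds in $\mathbb P^6$ with a ruled hyperplane section, provided they lie on no fourfold of degree at most $15$. See also [AT].

### New results

Let $H$ denote the hyperplane class.

**Theorem A.** *For every $m$ there is $d_0$ such that $K_X-mH$ is big for every smooth fourfold $X\subset\mathbb P^7$ of degree at least $d_0$. In particular, smooth fourfolds in $\mathbb P^7$ not of general type form finitely many families.*

Together with [Sc], this proves the conjecture in codimension three for all $N\ge7$. The next two theorems hold in all dimensions.

**Theorem B.** *Let $M\subset\mathbb P^r$ be a smooth projective variety. There are constants $\varepsilon,b,s_0>0$, depending only on $M$, with the following property. Let $X\subset M$ be a smooth subvariety of dimension $n$ and codimension $c$, with $1\le c\le n$, whose numerical class is a multiple of $H^c$. Let $s$ be the least degree of a form vanishing on $X$ but not on $M$. Then:*

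1. *$K_X-(\varepsilon s-b)H$ is big.*
2. *If $c=n$ and $s\ge s_0$, then $\Omega_X$ is big, that is, $H^0(X,(S^j\Omega_X)(-1))\ne0$ for some $j\ge1$.*

The condition on the class is automatic for $M=\mathbb P^N$. It is also automatic for quadrics and other complete intersections when $c<n$. Thus **a smooth $n$-fold in $\mathbb P^N$, $N\le2n$, that is not of general type lies on a hypersurface whose degree is bounded in terms of $N$ alone.** This fails in $\mathbb P^{2n+1}$.

**Theorem C.** *Fix $n\ge2$, $n<N\le 2n$, and integers $m,t$. Every smooth $n$-fold $X\subset\mathbb P^N$ of sufficiently large degree has the following properties.*

1. *If $X$ lies on an $(n+1)$-dimensional variety of degree at most $t$, then $K_X-mH$ is big.*
2. *If $S$ is a general linear surface section of $X$, then $K_S-mH$ is big.*

Theorem C removes the exceptions in [FO] and [Sa]. Part 2 also bounds Fano and Calabi–Yau fibrations over curves in $\mathbb P^{2n}$, because $K_S-(n-2)H$ is not big for these. Theorems B and C together recover the codimension two results for $\mathbb P^N$ with $N\ge4$ and for quadrics of dimension at least $5$.

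We do not prove the full conjecture. It remains open for $N=2n$ with $n\ge3$, and for $N=2n-1$ with $n\ge5$. There our theorems reduce it to subvarieties that lie on a hypersurface of bounded degree but on no $(n+1)$-fold of bounded degree.

### Method

The main outside input is the converse to Bézout's inequality of Chardin–Philippon [CP] and Walsh [Wa]. It replaces Halphen's genus bound. Positivity of the normal bundle is used as in [Sc], and Siu's criterion is applied on a projective bundle as in [Br].

For Theorem A we also need a quantitative form of the principle of Fulton–Hansen and Zak that unramified maps in low codimension are embeddings [FH, Za]. We obtain it from the Hodge index theorem and combine it with the Hodge–Riemann relations.

## 2. Tools

For a smooth $n$-fold $X\subset\mathbb P^N$ of degree $d$ and codimension $c$, let $\mathcal N$ be the normal bundle, and put
$$A=c_1(\mathcal N)=K_X+(N+1)H,\qquad a_i=A^iH^{n-i}.$$
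We omit pullbacks from the notation. The letter $C$ denotes positive constants independent of $X$. We use three standard facts.

* **(F1)** $\mathcal N(-1)$ is globally generated, and $c_c(\mathcal N)=dH^c$.
* **(F2)** $X$ is cut out scheme-theoretically by forms of degree $d$ [Mu]. The double point divisor $(d-n-2)H-K_X=(d+c-1)H-A$ is base point free [BM].
* **(F3)** (Siu's criterion [La, Theorem 2.2.15].) If $D,D'$ are nef $\mathbb Q$-divisors on a projective variety of dimension $k$ and $D^k>kD^{k-1}D'$, then $D-D'$ is big.

By (F3), $K_X-mH$ is big as soon as $a_n/a_{n-1}$ is large in terms of $m$ and $N$.

### Globally generated bundles

Let $E$ be a rank $r$ bundle on a smooth projective variety $Y$, with a surjection $\mathcal O^{r+k+1}\to E$, $k\ge0$. Let $P_E\subset Y\times\mathbb P^{r+k}$ be the bundle of lines in the kernel, and let $\xi$ be the hyperplane class of the second factor.

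The class $\xi^{k+j}$ pushes forward to $c_j(E)$. Hence the product of $c_j(E)$ with an effective cycle is represented by an effective cycle. We use this without comment.

**Lemma 2.1.** *Let $\dim Y=j$, let $H$ be ample, and let $\tau>0$ be rational. Suppose that $c_j(E)>(j+k)\,\tau\,c_{j-1}(E)H$. Then $\xi-\tau H$ is big on $P_E$, and $c_1(E)B^{j-1}\ge\tau HB^{j-1}$ for every nef $B$.*

*Proof.* Apply (F3) on $P_E$, which has dimension $j+k$. Then intersect $\xi-\tau H$ with $\xi^kB^{j-1}$. ∎

**Lemma 2.2.** *If $E\to E'$ is a generic isomorphism of globally generated bundles, then $c_j(E')-c_j(E)$ is represented by an effective cycle.*

*Proof.* Let $1\le j\le r$. Choose $r-j+1$ general sections of $E$ and regard them as one section of $E\boxtimes\mathcal O(1)$ on $Y\times\mathbb P^{r-j}$. Its zero scheme $Z$ is smooth of codimension $r$ or empty. No component of $Z$ lies over the degeneracy locus of $E\to E'$.

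So the components of $Z$ are components, of multiplicity one, of the zero scheme of the induced section of $E'\boxtimes\mathcal O(1)$. This bundle is globally generated. Therefore the other components of the normal cone contribute nonnegative cycles to its top Chern class [Fu, Theorem 12.1(a)]. Now push forward to $Y$. ∎

### Equations of small degree

**Lemma 2.3.** *Let $X\subset\mathbb P^N$ be a variety of codimension $c$ and degree $d$. There are forms $f_1,\dots,f_c$ vanishing on $X$, of degrees $\delta_1\le\dots\le\delta_c$, whose differentials are independent at a general point of $X$ and which satisfy*
$$\delta_1\cdots\delta_c\le C(N)\,d.$$

*Proof.* Work in an affine chart meeting $X$. By [Wa, Theorem 1.3], $X$ is an irreducible component of the zero set of polynomials $g_1,\dots,g_c$ of degrees $t_1\le\dots\le t_c$ with $\prod t_i\le Cd$.

Let $(R,\mathfrak m)$ be the local ring of $\mathbb P^N$ along $X$, and let $\ell$ be the length of $R/(g_1,\dots,g_c)$. The refined Bézout theorem [Fu, §12.3] gives $\ell d\le\prod t_i$. Hence $\ell\le C$.

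Suppose that for some $0\le j<c$ we have found polynomials $f_1,\dots,f_j$ forming part of a regular system of parameters of $R$, with $\deg f_i\le Ct_i$. Put $\bar R=R/(f_1,\dots,f_j)$.

Some $g\in\{g_1,\dots,g_{j+1}\}$ has order $k\le\ell$ in $\bar R$. Otherwise $R/(g_1,\dots,g_c)$ would surject onto $\bar R/((g_{j+2},\dots,g_c)+\mathfrak m^{\ell+1})$. That ring has length at least $\ell+1$, since $\bar R/(g_{j+2},\dots,g_c)$ has positive dimension.

Consider the derivations that send $h$ to a maximal minor of the Jacobian matrix of $(f_1,\dots,f_j,h)$. They are tangent to $\{f_1=\dots=f_j=0\}$ and span its tangent space at a general point of $X$. Applying $k-1$ suitable ones to $g$ gives a polynomial $f_{j+1}$ of order exactly one in $\bar R$. Its degree is at most $t_{j+1}+\ell\sum_{i\le j}\deg f_i\le Ct_{j+1}$.

Continue until $j=c$, then homogenize and reorder. ∎

For smooth $X$, the $df_i$ give a generic isomorphism $\mathcal N\to\bigoplus\mathcal O_X(\delta_i)$. In particular,
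$$(\delta_1+\dots+\delta_c)H-A\quad\text{is effective.}\tag{2.1}$$

### Hodge index seminorms

Call a real symmetric bilinear form $q$ *Lorentzian* if it has at most one positive eigenvalue. On a smooth projective $n$-fold, the Hodge index theorem shows that $xy\,\nu_1\cdots\nu_{n-2}$ is Lorentzian on $N^1_{\mathbb R}$ when the $\nu_i$ are nef. Applied on $P_E$, it shows the same for $xy\,c_{n-2}(E)$ when $E$ is globally generated.

Given a base point $h$ with $q(h,h)>0$, put
$$\|x\|_q^2=2\,\frac{q(x,h)^2}{q(h,h)}-q(x,x).$$
Since $q\le0$ on $h^\perp$, this defines a seminorm, and
$$|q(x,y)|\le\|x\|_q\|y\|_q,\qquad q(x,x)\le\frac{q(x,h)^2}{q(h,h)}.\tag{2.2}$$
For ample $L$, write $\|\cdot\|_L$ for the norm of the form $xyL^{n-2}$ with base point $L$.

**Lemma 2.4.** *If all the classes $\nu_i$ and $L-\nu_i$ are nef, then*
$$|xy\,\nu_1\cdots\nu_{n-2}|\le7^{n-2}\|x\|_L\|y\|_L.$$

*Proof.* By continuity we may assume that these classes are ample. Let $\nu$ be one of the $\nu_i$ and let $\Theta$ be a product of $n-3$ ample classes. Put $q_\mu(x,y)=xy\mu\Theta$, and use the base point $L$ throughout.

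For $\mu=\nu$ or $\mu=L-\nu$ we have
$$q_\mu(x,L)=q_L(x,\mu),\qquad \|\mu\|_{q_L}^2\le 2\,\frac{q_L(\mu,L)^2}{q_L(L,L)}\le2q_\mu(L,L).$$
Hence $q_\mu(x,L)^2/q_\mu(L,L)\le2\|x\|^2_{q_L}$. By (2.2),
$$-q_\nu(x,x)=-q_L(x,x)+q_{L-\nu}(x,x)\le3\|x\|_{q_L}^2.$$
Therefore $\|x\|^2_{q_\nu}\le7\|x\|_{q_L}^2$. Now replace the factors of $L^{n-2}$ by the $\nu_i$ one at a time, and apply (2.2). ∎

### Bounded resolutions

**Lemma 2.5.** *Given $N$ and $t$, there is $k$ with the following property. Every variety $V\subset\mathbb P^N$ of degree at most $t$ has a resolution $\pi:\widetilde V\to V$, isomorphic over the smooth locus, carrying a very ample divisor $\Lambda$ such that:*

* *$T_{\widetilde V}(\Lambda)$ and $\Lambda\pm K_{\widetilde V}$ are globally generated;*
* *$kH-\Lambda$ is linearly equivalent to an effective divisor supported over $\operatorname{Sing}V$.*

*Proof.* For a single $V$ this follows from Hironaka's theorem, because the resolution can be taken to be the blow-up of an ideal cosupported in $\operatorname{Sing}V$. The varieties $V$ form a bounded family. Make the construction on a geometric generic fibre, spread it out, and use Noetherian induction on the base. ∎

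## 3. Proof of Theorem B

Constants in this section depend only on $M$. Put $d=\deg X$, so that $[X]\equiv\lambda H^c$ with $\lambda=d/\deg M$.

Apply Lemma 2.3 to $X\subset\mathbb P^r$. From the resulting forms select $c$ whose differentials are independent on $T_xM$ at a general $x\in X$. They do not vanish on $M$. So their degrees $\delta_1,\dots,\delta_c$ are all at least $s$, and their product is at most $Cd$.

Fix $a\ge0$ such that $T_M(a)$ is globally generated, and put $E_0=N_{X/M}(a)$. Lemma 2.2, applied to $E_0\to\bigoplus\mathcal O_X(\delta_i+a)$, shows that
$$C\,\frac ds\,H^j-c_j(E_0)\quad\text{is effective for }0\le j<c.\tag{3.1}$$

Put $E=N_{X/\mathbb P^r}(-1)$. This is a quotient of $\mathcal O^{r+1}$, with kernel $\mathcal K$ of rank $n+1$. The divisor
$$B=c_1(E)+H=K_X+(n+2)H$$
is very ample. Let $Y$ be the intersection of $n-c$ general members of $|B|$, and put $h=H^cY$.

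A fixed cohomology class $\beta$ on $M$ satisfies $|\beta\cdot Z|\le C\deg Z$ for all effective cycles $Z$ of complementary dimension. So (3.1) gives $|\beta\,c_j(E_0)\,Y|\le Cdh/s$ whenever $j<c$ and $\beta$ has codimension $c-j$.

For $i\le c$, both $c_i(E)$ and $c_i(N_{X/M})$ have the form $c_i(E_0)+\sum_{j<i}\beta_j\,c_j(E_0)$, with fixed classes $\beta_j$ on $M$. Also $c_c(N_{X/M})Y=\lambda h$ by the self-intersection formula. It follows that
$$c_c(E)Y\ge\Big(\frac1{\deg M}-\frac Cs\Big)dh,\qquad c_{c-1}(E)HY\le\frac Cs\,dh.$$

For large $s$, Lemma 2.1 therefore applies to $E|_Y$, with $k=n$ and $\tau=\varepsilon' s$ for a fixed rational $\varepsilon'>0$. It gives
$$B^n\ge c_1(E)B^{n-1}\ge\tau HB^{n-1}.$$
By (F3), $B-\frac{\tau}{2n}H$ is big. This proves part 1 for large $s$. Since $B$ is ample, the remaining values of $s$ are covered by enlarging $b$.

Now let $c=n$, so that $Y=X$. Once $\tau\ge2$, Lemma 2.1 shows that $\xi-2H$ is big. Thus $(S^l\mathcal K^*)(-2l)$ has a nonzero section for some $l\ge1$. The sequence
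$$0\to\Omega_X(1)\to\mathcal K^*\to\mathcal O_X(1)\to0$$
filters this bundle with quotients $(S^j\Omega_X)(-l)$, $0\le j\le l$. One of these has a nonzero section, and necessarily $j\ge1$. This proves part 2. ∎

## 4. Proof of Theorem C

**Proposition 4.1.** *Let $n\ge2$ and $N\le2n$. Let $X\subset\mathbb P^N$ be a smooth $n$-fold lying on an $(n+1)$-fold $W$ of degree $t$, with $X\not\subset\operatorname{Sing}W$. Then*
$$a_i=\frac{d^{i+1}}{t^i}+O(d^{i+3/4})\qquad(0\le i\le n),$$
*with constants depending only on $N$ and $t$.*

*Proof.* **Step 1: $a_1\ge d^2/t$.** On a smooth birational model $X'\to X$, the tangent spaces of $W$ along $X$ extend to a subbundle $\mathcal T\subset T_{\mathbb P^N}|_{X'}$. The quotient $\mathcal F$ has rank $c-1$ and is a quotient of $\mathcal N$.

Intersect the graph $X'\hookrightarrow X'\times\mathbb P^N$ with $X'\times W$. The intersection class is $tH^{c-1}$. The normal cone lies in the globally generated bundle $T_{\mathbb P^N}|_{X'}$ and has $\mathcal T$ as a component of multiplicity one. By [Fu, Theorem 12.1(a)], $tH^{c-1}-c_{c-1}(\mathcal F)$ is effective. Since $c\le n$, (F1) gives
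$$d^2=(A-c_1(\mathcal F))\,c_{c-1}(\mathcal F)H^{n-c}\le A\,c_{c-1}(\mathcal F)H^{n-c}\le ta_1.$$

**Step 2: the value of $a_1$.** Cut by $n-2$ general hyperplanes to get a smooth surface $S$ on a threefold $V$ of degree $t$. Take $\pi:\widetilde V\to V$ as in Lemma 2.5, and let $\widetilde S$ be the strict transform of $S$.

Outside a finite set $\Sigma\subset V$, the fibres of $\pi$ have dimension at most one and $\widetilde S\to S$ is an isomorphism. Let $\gamma\subset S$ be an irreducible curve that avoids $\Sigma$ and is not contained in $\operatorname{Sing}V$. Identify it with its lift to $\widetilde S$. Adjunction and Lemma 2.5 give
$$\widetilde S\gamma=K_S\gamma-K_{\widetilde V}\gamma=A\gamma+O(H\gamma).\tag{4.1}$$

Put $y=\widetilde S-(d/t)H$. Then $yH^2=0$, so $y^2H\le0$ by the Hodge index theorem. Applying (4.1) to a general hyperplane section of $S$ gives $y^2H=a_1-d^2/t+O(d)$. Together with Step 1, this yields
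$$a_1=d^2/t+O(d),\qquad y^2H=O(d).\tag{4.2}$$

**Step 3: the value of $a_2$.** Wedge products $v_1\wedge\dots\wedge v_c$ of vector fields on $\mathbb P^N$ span a very ample subsystem of $|A|$. Let $\gamma\subset S$ be cut out by a general member. It is smooth and irreducible, and (4.1) applies to it.

By (F2), $\gamma$ is cut out on $S$ by linear combinations of the determinants $\det(v_i(F_j))$, where the $F_j$ are equations of $X$ of degree $d$. So $\gamma$ is cut out in $\mathbb P^N$ by forms of degree $cd$.

Put $k=cd+1$. Let $R\subset\widetilde V$ be the pullback of a general hypersurface of degree $k$ containing $\gamma$. The base locus $\pi^{-1}(\gamma)$ has dimension one and the system defines a birational map. Hence $R$ is integral, by Bertini's theorem.

Being singular at a general point of $\gamma$ imposes two conditions on $R$. Being singular at any given point of $\gamma$ imposes at least one, because $\widetilde S\cong S$ there. So $R$ is smooth along $\gamma$, and we may desingularize it away from $\gamma$.

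On this surface, $H^2=kt$, $H\gamma=a_1$, and
$$\gamma^2=\deg N_{\gamma/\widetilde V}-ka_1=a_2+\widetilde S\gamma-ka_1\ge-Cd^3.$$
For the intersection form with base point $H$, we get $\|\gamma\|^2=O(d^3)$. By (4.2) we also have $\|y\|^2=O(d^2)$. Hence $y\gamma=O(d^{5/2})$. By (4.1) and (4.2), this says
$$a_2=d^3/t^2+O(d^{5/2}).$$

**Step 4: the other $a_i$.** On $X$ put $x=A-(d/t)H$. The values of $a_1$ and $a_2$ give $\|x\|_H=O(d^{5/4})$.

Put $\nu=A/(d+c-1)$. By (F2), both $\nu$ and $H-\nu$ are nef. In particular $\nu$ and $H$ have norm at most $\sqrt{2d}$. Lemma 2.4 gives
$$a_{i+1}-(d/t)a_i=xA^iH^{n-1-i}=O(d^{i+7/4})\qquad(0\le i<n).$$
The proposition follows by induction on $i$. ∎

*Proof of Theorem C.* For part 1, let $W$ be the given $(n+1)$-fold. If $X\subset\operatorname{Sing}W$, then $X$ is a component of $\operatorname{Sing}W$ and so has bounded degree. Otherwise Proposition 4.1 shows that $a_n/a_{n-1}\to\infty$ as $d\to\infty$, and (F3) applies.

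For part 2, suppose that $K_S-mH$ is not big. By (F3) on $S$, we have $a_2\le Ca_1$. The sequence $(a_i)$ is log-concave by the Hodge index theorem, so $a_c\le Ca_1$.

Choose $c$ general sections of $\mathcal N$. Wedging with all but one of them, in each possible way, gives a generic isomorphism $\mathcal N\to(\det\mathcal N)^{\oplus c}$. Lemma 2.2, (F1) and (2.1) now give
$$d^2\le a_c\le Ca_1\le Cd\,\delta_c.$$
By Lemma 2.3, the product $\delta_1\cdots\delta_{c-1}$ is therefore bounded.

So $X$ lies on an $(n+1)$-dimensional component of $\{f_1=\dots=f_{c-1}=0\}$. This component has bounded degree and is smooth at a general point of $X$. Proposition 4.1 and the inequality $a_2\le Ca_1$ then bound $d$. ∎

## 5. Proof of Theorem A

Suppose that there is a sequence of smooth fourfolds $X\subset\mathbb P^7$ with $d\to\infty$ and $K_X-mH$ not big.

By Theorem B we may assume that the least degree $s$ of a hypersurface containing $X$ is constant. By Theorem C, the degrees in Lemma 2.3 satisfy $\delta_1\delta_2\to\infty$. Put $\delta=\delta_1+\delta_2+\delta_3$. Then
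$$\delta H-A\ \text{ is effective},\qquad \delta=o(d).$$
From now on constants depend only on $s$, and $o(\cdot)$ refers to the sequence.

Put $T=c_2(\mathcal N)$. We will show that $TH$ is nearly proportional to $H^3$. The Hodge–Riemann relations will then give $T^2\ge d^3/C$, which leads to a contradiction.

### Set-up

Let $V=\{f=0\}$ be a hypersurface of degree $s$ containing $X$. By minimality of $s$, it is integral and $X\not\subset\operatorname{Sing}V$. Take $\pi:\widetilde V\to V$ and $\Lambda$ as in Lemma 2.5, and let $\widetilde X$ be the strict transform of $X$.

Let $\mathfrak j\subset\mathcal O_X$ be the ideal generated by the partial derivatives of $f$. Choose a log resolution $X'\to X$ of $\mathfrak j$ that dominates $\widetilde X$. Write
$$\mathfrak j\mathcal O_{X'}=\mathcal O(-J),\qquad Q=sH-J,\qquad G=Q-H.$$
The partial derivatives generate $\mathcal O(G)$, and $df$ induces a surjection $\mathcal N\to\mathcal O(Q)$ on $X'$. Hence $c_3(\mathcal N(-Q))=0$. By (F1), this reads
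$$TQ=dH^3+AQ^2-Q^3.\tag{5.1}$$

The classes $H,Q,\Lambda,A$ are nef on $X'$, and $sH-Q$, $CH-\Lambda$, $\delta H-A$ are effective. So a product of four of them, with $j$ factors equal to $A$, is $O(d\delta^j)$. Since $TH^2\le TQH\le sTH^2$, equation (5.1) gives
$$(1/s+o(1))\,d^2\le TH^2\le(1+o(1))\,d^2.\tag{5.2}$$
Write $\|\cdot\|_T$ for the seminorm of the Lorentzian form $xyT$ with base point $H$.

### Step 1. The ramified part of $J$ is small

The map $\widetilde X\to X$ is an isomorphism over the generic point of each prime divisor $D\subset X$. Call $D$ *ramified* if $d\pi:T_{\widetilde V}\to T_{\mathbb P^7}$ is not injective at the corresponding point of $\widetilde X$. Put $m_D=\operatorname{ord}_D\mathfrak j$, and write
$$\mathfrak j=\mathfrak j_0\cdot\mathcal O_X\Big(-\sum_{D\text{ unramified}}m_DD\Big),\qquad \mathfrak j_0\mathcal O_{X'}=\mathcal O(-J_0).$$
Then $0\le J_0\le J$. We claim that
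$$TGJ_0=O(d\delta).\tag{5.3}$$

Let $D$ be ramified, with strict transform $D'\subset X'$. At the generic point of $D'$, the image of $d\pi$ contains $T_X$ and has dimension at most $5$. Both $T_{\widetilde V}(\Lambda)$ and $T_{\mathbb P^7}(\Lambda)$ are globally generated. So there are sections $v_1,\dots,v_5$ of $T_{\mathbb P^7}(\Lambda)|_{D'}$ that are generically independent and whose span generically contains $T_X$.

Wedging with $v_1\wedge\dots\wedge v_5\wedge v$, for two general vector fields $v$, gives a generically surjective map
$$\mathcal N|_{D'}\to\mathcal O(\Lambda')^{\oplus2},\qquad\Lambda'=8H+5\Lambda.$$
On a smooth birational model of $D'$, this map factors through a rank two quotient bundle $\mathcal F$ of $\mathcal N$. By (F1) and Lemma 2.2,
$$d\,H^3D=(A-c_1(\mathcal F))\,c_2(\mathcal F)\le A\,c_2(\mathcal F)\le A\Lambda'^2D'.$$

Multiply by $m_D$ and sum over the ramified $D$. This gives $dH^3J_0\le A\Lambda'^2J=O(d\delta)$. By (5.1),
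$$0\le TGJ_0\le TQJ_0\le dH^3J_0+AQ^2J=O(d\delta),$$
which proves (5.3).

### Step 2. A formal equation of $V$ with controlled poles

Fix $x'\in X'$ with image $x\in X$, and put $R=\mathcal O_{X,x}$. Choose étale coordinates on $\mathbb P^7$ at $x$ in which $X=\{y_1=y_2=y_3=0\}$. They identify the completion of $\mathcal O_{\mathbb P^7,x}$ along $X$ with $R[[y_1,y_2,y_3]]$.

The linear coefficients $e_1,e_2,e_3\in R$ of a local equation $f$ generate $\mathfrak j$. Number them so that $e=e_3$ generates $\mathfrak j\mathcal O_{X',x'}$. Write $e_i=hw_i$, where $h$ is an equation of $\sum_{D\text{ unramified}}m_DD$. Then $w=w_3$ is a local equation of $J_0$ at $x'$.

By the formal implicit function theorem, in $R[1/e][[y]]$ the element $f$ is a unit times
$$u=y_3-\sum_{k\ge1}\phi_k(y_1,y_2),$$
where $\phi_k$ is homogeneous of degree $k$. Moreover $e^{2k-1}\phi_k$ has coefficients in $R$. To see this, substitute $(y_1,y_2,y_3)=(e^2Y_1,e^2Y_2,eY_3)$ in $f$, divide by $e^2$, and solve for $Y_3$ over $R$.

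We claim the stronger bound
$$w^{2k-1}\phi_k\in R[y_1,y_2].\tag{5.4}$$
Since $R$ is normal, it suffices to check this at each prime divisor $D$ dividing $h$.

Such a $D$ is unramified. So over $\mathcal O_{X,D}$, the completion of $\widetilde V$ along $\widetilde X$ embeds as a smooth formal hypersurface in the completion of $\mathbb P^7$ along $X$. Let $g\in\mathcal O_{X,D}[[y]]$ be its equation. Then $g$ and $f$ generate the same ideal of $\mathbb C(X)[[y]]$.

The vector of linear coefficients of $g$ is proportional to $(w_1,w_2,w_3)$, and both vectors are unimodular over $\mathcal O_{X,D}$. Hence the coefficient of $y_3$ in $g$ is a unit times $w$. The substitution argument, applied to $g$, now proves (5.4).

### Step 3. $Q$ is nearly proportional to $H$ with respect to $T$

We claim that there is a rational number $\sigma\in[1,s]$, depending on $X$, such that
$$|xT(Q-\sigma H)|\le C\sqrt{d\delta}\,\|x\|_T\qquad\text{for all }x\in N^1(X')_{\mathbb R}.\tag{5.5}$$
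If $s=1$ then $Q=H$, so assume $s\ge2$.

Take a general vector $p\in\mathbb C^8$. The derivative $\partial_pf$ defines a smooth divisor $\Gamma\in|G|$, possibly empty or disconnected, with no component in $J$. On the total space of $\mathcal O_{X'}(H)$, with fibre coordinate $t$, consider
$$F(x,t)=f(x+tp)/t.$$
This is a polynomial of degree $s-1$ in $t$. Its leading coefficient is the constant $f(p)\ne0$, and its constant term is $\partial_pf\ne0$.

Pull $F$ back to the total space of $\mathcal O(H-3J_0)$, locally by $t=w^3t'$. Take the components of $\{F=0\}$ that dominate $X'$, close them up in the projective completion of this line bundle, and normalize. We obtain a disjoint union $Z=\coprod Z_i$. Here $Z_i$ has degree $s_i$ over $X'$, and $\sum s_i\le s-1$. The discarded components lie over $J_0$.

**Claim.** *The subvariety $\Gamma\times\{t'=0\}$ lifts isomorphically to a divisor $\widetilde\Gamma$ in the smooth locus of $Z$, along which $t'$ is a local equation of $\widetilde\Gamma$.*

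*Proof.* Let $x'\in\Gamma$, put $O=\mathcal O_{X',x'}$, and use the notation of Step 2.

Under $(x,t)\mapsto[x+tp]$, each $y_i$ pulls back to an element of $tR[[t]]$, and each coefficient $a\in R$ pulls back to an element of $a+tR[[t]]$. In particular, the coefficient of $t^j$ in the pullback of $w^{-l}$ lies in $w^{-l-j}R$. By (5.4), $u$ therefore pulls back to
$$\sum_{j\ge1}u_jt^j,\qquad w^{2j-1}u_j\in R.$$
Here $u_1=\partial_pf/e$ is a local equation of $\Gamma$.

Since $3j-3\ge2j-1$ for $j\ge2$, the series
$$U=u_1+\sum_{j\ge2}u_j\,w^{3j-3}\,t'^{\,j-1}$$
lies in $O[[t']]$. In $O[1/e][[t']]$, the element $F$ is a unit times $U$.

The map $O[[t']]/(U)\to O[1/e][[t']]/(U)$ is injective. Indeed, the source is $t'$-adically separated, $t'$ is a nonzerodivisor in the target, and modulo $t'$ the map is the injection $\mathcal O_{\Gamma,x'}\to\mathcal O_{\Gamma,x'}[1/e]$. Hence $U$ divides $F$ in $O[[t']]$.

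So $\{U=0\}$ is a smooth formal branch of $\{F=0\}$ at $(x',0)$, and $t'$ cuts out $\Gamma$ on it. It belongs to a dominating component, because no component of $\Gamma$ lies in $J_0$. If $x'\notin J$, it is the only branch.

Let $\widetilde\Gamma$ be the closure in $Z$ of the unique lift of $(\Gamma\setminus J)\times\{0\}$. It is finite and birational over the smooth divisor $\Gamma$, hence isomorphic to it. The point of $Z$ corresponding to the branch $\{U=0\}$ lies on $\widetilde\Gamma$ and has completed local ring $\widehat O[[t']]/(U)$. This proves the claim. ∎

By the claim, the normal bundle of $\widetilde\Gamma$ is the restriction of $\mathcal O(H-3J_0)$. Desingularize $Z$ away from $\widetilde\Gamma$, and put $\Gamma_i=\widetilde\Gamma\cap Z_i$.

The equation $F=0$ shows that $t$ is integral over $X'$. So on $Z_i$ it is a regular nonzero section of $\mathcal O(H)$, and it vanishes on $\Gamma_i$. With intersection numbers taken on $Z_i$, we therefore have
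$$\theta_i:=\frac{\Gamma_iHT}{H^2T}\in[0,1].$$
Put $z_i=\Gamma_i-\theta_iH$. Then $z_iHT=0$. By the formula for the normal bundle and (5.3),
$$\|z_i\|_T^2=-z_i^2T=(\theta_i^2-\theta_i)H^2T+3\Gamma_iJ_0T\le Cd\delta.$$

The pushforwards of the $z_i$ to $X'$ add up to $G-(\sum s_i\theta_i)H$. Applying (2.2) on each $Z_i$ gives (5.5), with $\sigma=1+\sum s_i\theta_i$.

### Step 4. A complementary Lorentzian class

Put
$$T'=(64d-8)H^2-6AH-T.$$
We claim that the form $xyT'$ is Lorentzian on $N^1(X')_{\mathbb R}$.

Embed $X$ by quadrics. Let $\mathcal B$ be the blow-up of $X\times X$ along the diagonal, with first projection $p_1$. Let $\mathcal U$ be the pullback of the universal quotient bundle under the secant line map from $\mathcal B$ to the Grassmannian.

Then $p_{1*}c_6(\mathcal U)$ is the double point class of a general projection $\psi:X\to\mathbb P^6$ of this embedding. By the double point formula [Fu, Theorem 9.3], it equals
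$$\psi^*\psi_*[X]-\Big[c(\mathcal N)\,\frac{(1+2H)^7}{(1+H)^8}\Big]_2=64dH^2-(T+6AH+8H^2)=T'.$$

The morphism $p_1$ is smooth with connected fibres. So $xyT'=xy\,c_6(\mathcal U)$, computed on the smooth eightfold $\mathcal B\times_XX'$. This form is Lorentzian because $\mathcal U$ is globally generated.

By (5.2), we also have $T'H^2\ge d^2$ for large $d$.

### Step 5. The Hodge–Riemann relations

Fix a rational number $0<\epsilon\le1$, to be chosen later. The constants $C$ below do not depend on $\epsilon$, but the $o(\cdot)$ terms may.

Put $L=H+\epsilon Q+\eta$, where $\eta$ is an ample rational class on $X'$. For each $X$, take $\eta$ so small that
$$\|\eta\|_T,\ \|\eta\|_L\le1,\qquad\|H\|_L,\ \|Q\|_L\le C\sqrt d,\qquad\|A\|_L\le C\delta\sqrt d.$$
This is possible because $L^4\ge d$ and $\|\nu\|_L^2\le2(\nu L^3)^2/L^4$ for nef $\nu$.

Lemma 2.4 applies to the classes $H$ and $\epsilon Q$, and by (F2) also to $A/(d+2)$. Thus, for all $x,y\in N^1(X')_{\mathbb R}$,
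$$|xyH^2|,\quad \epsilon^2|xyQ^2|,\quad d^{-1}|xy(T+T')|\ \le\ C\|x\|_L\|y\|_L.\tag{5.6}$$
Since $\delta=o(d)$, equations (5.1) and (5.6) give
$$xTQ=d\,xH^3+o(d^{3/2})\|x\|_L.\tag{5.7}$$
In particular $|xTQ|\le Cd^{3/2}\|x\|_L$ for large $d$.

Next we compare the two seminorms. By Step 4 and (2.2),
$$-x^2T\le\frac{(xHT')^2}{H^2T'}-x^2(T+T').$$
By (5.6), $|xHT'|\le|xHT|+Cd^{3/2}\|x\|_L$. Using (5.2) and (5.6) again, we obtain
$$\|x\|_T\le C\sqrt d\,\|x\|_L+C\,|xTH|/d.$$
On the other hand, (5.5) and (5.7) give
$$|xTH|\le Cd^{3/2}\|x\|_L+o(d)\|x\|_T.$$
Combining the last two inequalities shows that, for large $d$,
$$\|x\|_T\le C\sqrt d\,\|x\|_L.\tag{5.8}$$

Now put $\alpha=T-(d/\sigma)H^2$. From (5.5)–(5.8) we get
$$|x\alpha H|\le o(d^{3/2})\|x\|_L,\qquad|x\alpha Q|\le Cd^{3/2}\|x\|_L,\qquad|x\alpha\eta|\le Cd\,\|x\|_L.$$
Hence $\alpha H^2=o(d^2)$, and for large $d$,
$$|x\alpha L|\le C\epsilon\,d^{3/2}\|x\|_L.\tag{5.9}$$

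Write the Lefschetz decomposition on the fourfold $X'$ as
$$\alpha=\alpha_0L^2+\alpha_1L+\alpha_2.$$
Here $\alpha_0\in\mathbb Q$, and $\alpha_1,\alpha_2$ are primitive rational classes of types $(1,1)$ and $(2,2)$. The class $\alpha_1$ is a divisor class by the Lefschetz $(1,1)$ theorem. Taking $x=\alpha_1$ in (5.9) gives $\|\alpha_1\|_L\le C\epsilon d^{3/2}$.

The Hodge–Riemann relations give $\alpha_2^2\ge0$. Therefore $\alpha^2\ge-\|\alpha_1\|_L^2\ge-C\epsilon^2d^3$, and
$$T^2=\alpha^2+\frac{2d}\sigma\,\alpha H^2+\frac{d^3}{\sigma^2}\ge\Big(\frac1{s^2}-C\epsilon^2-o(1)\Big)d^3.$$
Choose $\epsilon$ small in terms of $s$. Then $T^2\ge d^3/(2s^2)$ for large $d$.

### Step 6. Conclusion

The bundle $E=\mathcal N\oplus\mathcal N$ on $X$ is generated by a fixed number of sections, which come from vector fields on $\mathbb P^7$. It satisfies
$$c_4(E)=T^2+2A\,c_3(\mathcal N)\ge\frac{d^3}{2s^2}$$
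and
$$c_3(E)H=2d^2+2ATH\le2d^2+2\delta\,TH^2\le Cd^2\delta.$$
Lemma 2.1 with $B=A$ now gives
$$\frac{a_4}{a_3}\ge\frac{d}{C\delta}\longrightarrow\infty.$$
By (F3), $K_X-mH$ is big for large $d$. This contradicts the choice of the sequence and proves Theorem A. ∎
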